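# Degree as scale: the finite field Nikodym conjecture and Furstenberg sets over prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Nikodym set in $\mathbb F_q^n$ has at least $q^n-O_n(q^{n-2^{1-n}})$ points. This settles the finite field Nikodym conjecture in every dimension, uniformly in the characteristic. We also prove Zhang's conjecture that a subset of $\mathbb F_p^n$ containing $p^\beta$ points of a line in every direction has size at least $p^{\frac{n-1}2+\frac{n+1}2\beta-o(1)}$. Both proofs are multiscale arguments in which polynomial degree plays the role of scale.

Throughout, $n\ge2$, and constants in $\lesssim$, $\gtrsim$, $\asymp$ depend only on $n$. A polynomial *vanishes on a line* if its restriction to that line is the zero polynomial.

## 1. Results

### 1.1 Nikodym sets

A set $\mathcal N\subset\mathbb F_q^n$ is a *Nikodym set* if every point $z$ lies on a line $\ell$ with $\ell\setminus\{z\}\subset\mathcal N$. It is a *weak* Nikodym set if this is required only for $z\notin\mathcal N$. The finite field Nikodym conjecture (see [LSW, Ta]) asserts that $|\mathcal N|\ge(1-o(1))q^n$ as $q\to\infty$.

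The best previous results are as follows.

- The conjecture holds in the plane [FLS], and when the characteristic is bounded (Guo–Kopparty–Sudan [GKS]).
- For general $q$, the known densities are $0.38$ for $n=3$ (Lund–Saraf–Wolf [LSW]) and $2^{1-n}$ for larger $n$, the latter through the Kakeya bound of Bukh–Chao [BC].
- Chao and Yu [CY] proved the conjecture under an additional algebraic spreadness assumption on the lines.

**Theorem 1.** *Let $q$ be a prime power, $0<\delta\le1$, and $Z\subset\mathbb F_q^n$. Suppose every $z\in Z$ lies on a line $\ell_z\subset\mathbb F_q^n$ containing at most $\delta q$ points of $Z$. Then*
$$|Z|\lesssim \delta^{2^{1-n}}q^n .$$
*In particular, every weak Nikodym set has at least $q^n-C_nq^{n-2^{1-n}}$ points.*

The last statement is the case $Z=\mathbb F_q^n\setminus\mathcal N$, $\delta=1/q$. The saving in the exponent must tend to zero with $n$, by the constructions of Hunter–Pohoata–Verstraete–Zhang [HPVZ]. We do not claim that $2^{1-n}$ is optimal.

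### 1.2 Furstenberg sets

Let $p$ be prime and $0<\beta\le1$. Suppose $P\subset\mathbb F_p^n$ contains at least $p^\beta$ points of a line in every direction. Extending Wolff's planar problem [Wo], Zhang [Z1, Z2] constructed such sets with exponent $\frac{n-1}2+\frac{n+1}2\beta$ and conjectured that this exponent is the smallest possible.

The best previous results are as follows.

- Counting pairs and Dvir's polynomial method give the exponent $\max\{\frac{n-1}2+\beta,\ n\beta\}$. At $\beta=\frac12$, Zhang [Z1] improved this to $\frac n2+\Omega(n^{-2})$. The conjectured value there is $\frac{3n-1}4$.
- The case $n=2$ was settled by Lewko [Le] and Miao–Xie [MX].
- The case $n=3$ follows from the incidence theorem of Pham–Shen–Tran–Xue [PSTX].

Gan's reduction to the plane [Ga] concerns a different problem, with no condition on directions. To our knowledge, Zhang's conjecture was open for every $n\ge4$.

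Call a line *$k$-rich* if it contains at least $k$ points of $P$.

**Theorem 2.** *Let $F$ be a field of characteristic $p$, with $p=\infty$ in characteristic zero. Let $k,u$ be integers with $2\le k\le u\le p$, and let $P\subset F^n$ be finite. If no nonzero polynomial of degree less than $u$ vanishes on all $k$-rich lines, then*
$$|P|\gtrsim\frac{k^{(n+1)/2}\,u^{(n-1)/2}}{\log^{n-2}(2u/k)} .$$

**Corollary 3.** *Let $p$ be prime, $2\le k\le p$, and $P\subset\mathbb F_p^n$. If $\mathcal L$ is a family of $k$-rich lines with distinct directions, then*
$$|P|\gtrsim\Big(\frac kp\Big)^{(n-1)/2}\frac{k\,|\mathcal L|}{\log^{n-2}(2p/k)} .$$

Taking all directions and $k=\lceil p^\beta\rceil$ gives Zhang's exponent for every $n$ and $\beta$. We do not know whether the logarithm can be removed when $n\ge4$. Corollary 3 is also the prime-field analogue of the two-ends Furstenberg conjecture of Wang and Wu [WW].

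### 1.3 Method and credits

Shen [Sh] proves the sharp Furstenberg bound in $\mathbb Q_p^2$. His key idea is that the multiscale scheme of Orponen–Shmerkin [OS] and Ren–Wang [RW] does not need Euclidean geometry. One records directions by slopes, cuts the range of scales into intervals according to a branching function, proves an estimate on each interval, and multiplies the estimates.

A finite field has no metric scales. Our proofs resemble this scheme, with **degree in place of scale, and the Hilbert function in place of the covering number**. The proof of Theorem 2 also multiplies estimates over intervals. The proof of Theorem 1 is simpler: on each interval of degrees, either the dimension drops or the increments of the Hilbert function give the bound. No theorem of [Sh] is used.

Ideas are borrowed as follows.

- The method of multiplicities is that of [DKSS]. The second case in Section 2, for $W$ the whole space, is essentially the spread case of [CY].
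- Lifting lines by their slopes, with separate degree bounds for position and slope, comes from [Le, MX]. So does the expansion (3.2).
- Wronskians are used to count high-order zeros in [GK], and along lifted lines in [PSTX].
- Describing a variety by a sequence of degrees goes back to [CP, Wa]; see also [TYZ].

## 2. Proof of Theorem 1

Work over $\overline{\mathbb F}_q$. Let $W\subset\mathbb A^n$ be an irreducible variety of dimension $j\ge1$, with coordinate ring $A$. Let $A_{\le e}$ be the image in $A$ of the polynomials of degree at most $e$. Put $H(e)=\dim A_{\le e}$, so $H(e)=0$ for $e<0$. For $x\in W$ with maximal ideal $\mathfrak m_x$, put $\lambda_x(M)=\dim A/\mathfrak m_x^M$.

We use three standard facts, valid in every characteristic.

**(a)** (Bézout) If a polynomial $G$ of degree at most $d$ does not vanish on $W$, then the components of $W\cap\{G=0\}$ have dimension $j-1$, and their degrees sum to at most $d\deg W$.

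**(b)** (Chardin [Ch]) For $d\ge0$, we have $H(d)\le\deg W\binom{d+j}{j}$.

**(c)** For $x\in W$, we have $\lambda_x(M)\ge\binom{M-1+j}{j}\ge M^j/j!$. Indeed, the associated graded ring at $x$ has dimension $j$, so by Noether normalization it contains $j$ algebraically independent elements of degree one.

Let $Z_W=\{z\in Z:\ell_z\subset W\}$, where $\ell_z$ is regarded as a line over $\overline{\mathbb F}_q$. We prove by induction on $j$ that
$$|Z_W|\lesssim \delta^{2^{1-j}}q^j\deg W. \tag{2.1}$$
The theorem is the case $W=\mathbb A^n$.

If $j=1$ and $Z_W\neq\emptyset$, then $W$ is one of the lines $\ell_z$, so $|Z_W|\le\delta q$.

Now let $j\ge2$, and set
$$M_0=\lceil\delta^{-2^{1-j}}\rceil,\qquad d=q(2M_0+n).$$

**Case 1: some polynomial $G$ of degree at most $d$ vanishes on every $\ell_z$ with $z\in Z_W$, but not on $W$.**

Each of these lines lies in a component of $W\cap\{G=0\}$. By (a) and induction,
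$$|Z_W|\lesssim\delta^{2^{2-j}}q^{j-1}d\deg W\lesssim\delta^{2^{1-j}}q^j\deg W .$$

**Case 2: there is no such polynomial.**

Fix an integer $M$ with $M_0\le M<2M_0$. Then $M\delta<4$. Write $W_q=W\cap\mathbb F_q^n$.

First, the natural map
$$A_{\le q(M+n)}\longrightarrow\bigoplus_{x\in W_q}A/\mathfrak m_x^M$$
is surjective. By the Chinese remainder theorem, the full polynomial ring maps onto the right side. That ring is spanned by the products
$$\prod_{i=1}^n x_i^{\alpha_i}(x_i^q-x_i)^{\gamma_i},\qquad 0\le\alpha_i<q,\quad \gamma_i\ge0 .$$
Those with $\sum\gamma_i\ge M$ map to zero, and the others have degree at most $q(M+n)$. Hence
$$\sum_{x\in W_q}\lambda_x(M)\le H(q(M+n)). \tag{2.2}$$

Second, the natural map
$$A_{\le q(M-4)}\longrightarrow\bigoplus_{x\in W_q\setminus Z}A/\mathfrak m_x^M$$
is injective. Let a polynomial $G$ of degree at most $q(M-4)$ represent an element of the kernel, and let $z\in Z_W$. Since $\ell_z\subset W$, the restriction of $G$ to $\ell_z$ vanishes to order at least $M$ at each of at least $(1-\delta)q$ points. As $M(1-\delta)q>q(M-4)$, this restriction is zero. By the assumption of Case 2, $G$ vanishes on $W$. Hence
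$$H(q(M-4))\le\sum_{x\in W_q\setminus Z}\lambda_x(M). \tag{2.3}$$

Combining (2.2), (2.3) and (c) gives
$$|Z_W|\,\frac{M_0^j}{j!}\le H(q(M+n))-H(q(M-4)).$$
Sum this over the $M_0$ values of $M$. Each increment $H(qi)-H(q(i-1))$ occurs at most $n+4$ times, and only with $qi\le d$. By (b),
$$|Z_W|\,\frac{M_0^{j+1}}{j!}\le(n+4)H(d)\lesssim(qM_0)^j\deg W .$$
Thus $|Z_W|\lesssim M_0^{-1}q^j\deg W$, which gives (2.1). ∎

## 3. Three lemmas

In this section $F$ is algebraically closed, $N=n-1$, and $\kappa\ge1$ is an integer. Points of $F^n$ are written $(t,x)$ with $x\in F^N$. All line families are finite, and all lines have the form
$$\ell=\{(t,\ b_\ell+ta_\ell):t\in F\}.$$
We call $a_\ell\in F^N$ the *slope* of $\ell$.

Introduce slope variables $a=(a_1,\dots,a_N)$. For an integer $e\ge1$, put
$$R_e=\{S\in F[t,x,a]:\ \deg_{(t,x)}S\le\kappa e,\ \deg_aS\le e\}.$$
Write $S|_\ell=S(t,b_\ell+ta_\ell,a_\ell)\in F[t]$. For a family $Q$ of lines, define
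$$I(Q)=\{S:S|_\ell=0\text{ for all }\ell\in Q\},\qquad h_Q(e)=\dim R_e/(I(Q)\cap R_e).$$
The function $h_Q(e)$ is nondecreasing in both $Q$ and $e$, and
$$h_Q(e)\le(\kappa e+1)|Q|\le2\kappa e|Q|. \tag{3.1}$$

Let $\nabla$ and $\partial^\alpha$ denote derivatives in the $2N$ variables $(x,a)$. These preserve $R_e$. For $\ell\in Q$, define
$$\rho(\ell;Q,e)=\dim_{F(t)}\operatorname{span}_{F(t)}\{(\nabla S)|_\ell:\ S\in I(Q)\cap R_e\}.$$
This rank is nondecreasing in $e$ and nonincreasing in $Q$.

### 3.1 Small rank forces growth

**Lemma 4.** *Let $1\le e\le E\le p$ and $0\le c\le 2N$ be integers. If $\rho(\ell;Q,E)\le c$ for every $\ell\in Q$, then*
$$h_Q(E)\gtrsim(E/e)^{2N+1-c}\,h_Q(e).$$

*Proof.* We may assume $E\ge3e$. Put $M=\lfloor E/(3e)\rfloor$ and
$$U=\{S\in R_E:\ \partial^\alpha S\in I(Q)\text{ whenever }|\alpha|<M\}.$$
We estimate the codimension of $U$ in $R_E$ in two ways.

*Upper bound.* We claim that it suffices to impose the conditions for those $\alpha$ having at most $c$ nonzero entries. Suppose $S$ satisfies these conditions. Then $S\in I(Q)$. Assume inductively that all its derivatives of order $\mu-1$ lie in $I(Q)$, where $1\le\mu<M$.

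Fix $\ell\in Q$. The span defining $\rho(\ell;Q,E)$ projects injectively to some set $J$ of at most $c$ coordinates. We show that $(\partial^\alpha S)|_\ell=0$ for $|\alpha|=\mu$, by a second induction on $\sum_{i\notin J}\alpha_i$.

If this sum is zero, the assertion is one of the imposed conditions. Otherwise write $\partial^\alpha S=\partial_iG$, where $i\notin J$ and $G$ is a derivative of $S$ of order $\mu-1$. Then $G\in I(Q)\cap R_E$. By the second induction, $(\partial_jG)|_\ell=0$ for all $j\in J$. The choice of $J$ gives $(\nabla G)|_\ell=0$, proving the claim.

There are $O(M^c)$ such multi-indices, so
$$\operatorname{codim}U\lesssim M^ch_Q(E).$$

*Lower bound.* Choose a maximal sequence $\ell_1,\dots,\ell_s\in Q$ for which there are $f_j\in R_e$ with $f_j|_{\ell_i}=0$ for $i<j$ and $f_j|_{\ell_j}\ne0$. By maximality, an element of $R_e$ restricting to zero on these $s$ lines lies in $I(Q)$. Thus $h_Q(e)\le2\kappa es$.

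Put $\xi_j=(x-b_{\ell_j}-ta_{\ell_j},\ a-a_{\ell_j})$. The polynomials
$$f_j^M\,t^i\,\xi_j^\alpha\qquad(1\le j\le s,\quad 0\le i<\kappa Me,\quad|\alpha|<M)$$
lie in $R_{3Me}\subset R_E$. We check that they are independent modulo $U$.

Take a nontrivial linear combination, and let $j$ be the least index that occurs. Expand in the coordinates $(t,\xi_j)$. Terms with larger index have order at least $M$ in $\xi_j$. The terms with index $j$ sum to a polynomial of order less than $M$ in $\xi_j$, because $f_j|_{\ell_j}\ne0$. So some $\xi_j^\alpha$ with $|\alpha|<M$ has a nonzero coefficient in $F[t]$. Since $M\le p$, we have $\alpha!\ne0$ in $F$. The corresponding derivative is therefore nonzero on $\ell_j$, and the combination is not in $U$.

It follows that
$$\operatorname{codim}U\gtrsim s\kappa e\,M^{2N+1}\gtrsim M^{2N+1}h_Q(e).$$
Comparing the two bounds proves the lemma. ∎

### 3.2 Half of the rank survives at most points

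For $\Theta\subset F^N$ and $\theta\in\Theta$, let $r(\theta;\Theta,d)$ be the dimension of the space of gradients at $\theta$ of polynomials of degree at most $d$ vanishing on $\Theta$. Let $\Theta_z(Q)$ be the set of slopes of the lines of $Q$ through a point $z$.

**Lemma 5.** *Let $\kappa e<p$, $1\le w\le N$ and $\ell\in Q$. If $\rho(\ell;Q,e)\ge2w-1$, then*
$$r(a_\ell;\Theta_z(Q),6N^2e)\ge w$$
*for all but at most $5N^2\kappa$ points $z\in\ell$.*

*Proof.* Put $c=2w-1$. Choose $S_1,\dots,S_c\in I(Q)\cap R_e$ whose gradients on $\ell$ are independent over $F(t)$. Set $A_i=(\nabla_aS_i)|_\ell$ and $B_i=(\nabla_xS_i)|_\ell$. Define $F$-linear maps $\Phi_i:F^N\times F^N\to F[t]$ by
$$\Phi_i(v,v')=(A_i+tB_i)\cdot v+B_i\cdot v' .$$
The rows $(A_i+tB_i,\,B_i)$ are independent over $F(t)$. Hence the common kernel $T$ of the $\Phi_i$ satisfies
$$\dim_FT\le2N-c=2(N-w)+1 .$$

The images of the $\Phi_i$ span a space $\Omega\subset F[t]$ of dimension $\omega\le4N^2$. Its elements have degree at most $\kappa e<p$. Choose a monic basis with distinct degrees $d_1,\dots,d_\omega$. Its Wronskian has leading coefficient $\prod_{i<j}(d_j-d_i)\neq0$ and degree at most $\omega\kappa e$.

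Put $m=e+4N^2$. Call $\tau\in F$ *bad* if a nonzero element of $\Omega$ vanishes to order at least $m$ at $\tau$. Using that element in a basis shows that the Wronskian vanishes to order at least $m-\omega+1>e$ at $\tau$. So at most $4N^2\kappa$ values are bad.

Let $z=(\tau,b_\ell+\tau a_\ell)$, and expand
$$S_i(\tau+s,\ b_\ell+\tau a_\ell+sa,\ a)=\sum_{j\ge0}g_{ij}(a)s^j. \tag{3.2}$$
Every $g_{ij}$ vanishes on $\Theta_z(Q)$, because $S_i\in I(Q)$. Also $\deg g_{ij}\le e+j$, because each factor of $a$ coming from the $x$ variables carries a factor of $s$. For $j<m$, this degree is at most $6N^2e$.

Let $V_\tau\subset F^N$ be the common kernel of the gradients at $a_\ell$ of the $g_{ij}$ with $j<m$. It suffices to show $\dim V_\tau\le N-w$ outside the allowed exceptions.

Differentiate (3.2) at $a=a_\ell$ in a direction $v$, and put $t=\tau+s$. The left side becomes
$$(A_i+(t-\tau)B_i)\cdot v=\Phi_i(v,-\tau v).$$
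For $v\in V_\tau$, this polynomial vanishes to order at least $m$ at $\tau$. If $\tau$ is not bad, it is zero. Thus
$$\{(v,-\tau v):v\in V_\tau\}\subset T .$$
For distinct $\tau$, these subspaces intersect trivially. Since $\dim T\le2(N-w)+1$, at most one of them has dimension greater than $N-w$. There are therefore at most $4N^2\kappa+1\le5N^2\kappa$ exceptions. ∎

### 3.3 A Bézout inequality with varying equations

Call a finite set $\Theta\subset F^N$ *$(w,d)$-peelable* if every nonempty $\Theta'\subset\Theta$ contains a point $\theta$ with $r(\theta;\Theta',d)\ge w$.

**Lemma 6.** *Let $1\le d_1\le\dots\le d_N$ be integers. If $\Theta$ is $(w,d_w)$-peelable for each $w=1,\dots,N$, then $|\Theta|\lesssim d_1\cdots d_N$.*

*Proof.* Let $H_\Theta(d)$ be the dimension of the space of functions on $\Theta$ given by polynomials of degree at most $d$. We show that if $\Theta$ is $(w,d)$-peelable, then
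$$H_\Theta(Md)\lesssim M^{N-w}H_\Theta(d)\qquad\text{for all integers }M\ge1. \tag{3.3}$$
This suffices. The case $w=N$, with $M$ large, gives $|\Theta|\lesssim H_\Theta(d_N)$. The other cases give
$$H_\Theta(d_N)\lesssim d_1^N\prod_{w=1}^{N-1}(d_{w+1}/d_w)^{N-w}=d_1\cdots d_N .$$

To prove (3.3), let $\mathfrak a$ be the ideal of polynomials vanishing to order at least $M$ at every point of $\Theta$. Let $\Gamma$ be the dimension of the space of polynomials of degree at most $3Md$ modulo $\mathfrak a$.

*Upper bound.* Fix a monomial order refining total degree. A monomial is *standard* for an ideal if it is not the leading monomial of an element of that ideal. Then $\Gamma$ counts the standard monomials for $\mathfrak a$ of degree at most $3Md$. Likewise, $H_\Theta(d)$ counts those for the ideal of $\Theta$ of degree at most $d$.

If $G$ vanishes on $\Theta$, then $G^{3M}\in\mathfrak a$. So if $a^\alpha$ is standard for $\mathfrak a$, then $a^{\lfloor\alpha/(3M)\rfloor}$ is standard for the ideal of $\Theta$, where the floor is taken coordinatewise. Hence
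$$\Gamma\le(3M)^NH_\Theta(d).$$

*Lower bound.* List $\Theta$ as $\theta_1,\dots,\theta_s$ so that $r(\theta_i;\{\theta_i,\dots,\theta_s\},d)\ge w$ for every $i$. Let $U_i$ be the space of polynomials of degree at most $d$ vanishing at $\theta_i,\dots,\theta_s$. Then $U_1\subset\dots\subset U_{s+1}$, and $1\in U_{s+1}$.

Partition $\Theta$ by placing $\theta$ in $\Theta_j$ when $j$ is the largest index such that all of $U_j$ vanishes at $\theta$. If $\theta_i\in\Theta_j$, then $j\ge i$. So the gradients of $U_j$ have rank at least $w$ at every point of $\Theta_j$.

Since $F$ is infinite, for each nonempty $\Theta_j$ generic choices give:

- a tuple $g_j\in U_j^{\,w}$ vanishing on $\Theta_j$, with independent gradients at every point of $\Theta_j$;
- a polynomial $f_j\in U_{j+1}$ vanishing nowhere on $\Theta_j$, and vanishing on every $\Theta_{j'}$ with $j'>j$.

Also choose $H_{\Theta_j}(Md)$ polynomials $\varphi_{j,i}$ of degree at most $Md$ whose restrictions to $\Theta_j$ are independent. The polynomials
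$$f_j^M\varphi_{j,i}\,g_j^\alpha\qquad(\alpha\in\mathbb Z_{\ge0}^w,\ |\alpha|<M)$$
have degree at most $3Md$. We check that they are independent modulo $\mathfrak a$.

Suppose a nontrivial combination lies in $\mathfrak a$, and let $j$ be the largest index that occurs. Terms with smaller index vanish to order at least $M$ on $\Theta_j$, while $f_j$ is nonzero there. We obtain a sum $\sum_\alpha\psi_\alpha g_j^\alpha$ vanishing to order at least $M$ on $\Theta_j$. Here the $\psi_\alpha$ lie in the span of the $\varphi_{j,i}$ and are not all zero.

Let $\mu<M$ be the least value of $|\alpha|$ with $\psi_\alpha\neq0$. At $\theta\in\Theta_j$, the Taylor term of degree $\mu$ is
$$\sum_{|\alpha|=\mu}\psi_\alpha(\theta)\,(dg_j(\theta))^\alpha,$$
and it must be zero. The $w$ linear forms $dg_j(\theta)$ are independent. So every $\psi_\alpha$ with $|\alpha|=\mu$ vanishes on $\Theta_j$, and hence is zero. This is a contradiction.

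Therefore
$$\Gamma\gtrsim M^w\sum_jH_{\Theta_j}(Md)\ge M^wH_\Theta(Md).$$
The two bounds prove (3.3). ∎

## 4. Proof of Theorem 2

The hypothesis is a linear rank condition, so it persists under field extension. We may therefore assume that $F$ is algebraically closed. There are finitely many $k$-rich lines, and after a linear change of coordinates they all have the form used in Section 3.

Let $\eta>0$ be a small constant depending only on $n$, to be fixed in Steps 2 and 4.

Vanishing on a line imposes at most $u$ conditions on polynomials of degree less than $u$. Hence there are $\gtrsim u^N$ rich lines. Two points determine a line, so $|P|\gtrsim u^{N/2}$. This proves the theorem when $k<2\eta^{-2}$.

Assume from now on that $k\ge2\eta^{-2}$, and put
$$D=\lfloor\eta u\rfloor,\qquad\kappa=\lfloor\eta^2k\rfloor .$$
Then $\kappa\ge1$ and $D/\kappa\ge1/(2\eta)$. The implied constants in Steps 1–4 do not depend on $\eta$.

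### Step 1. A separated family

Choose rich lines $\ell_1,\ell_2,\dots$ as follows. If a nonzero $f_i\in F[t,x]$ of degree at most $D$ vanishes on $\ell_1,\dots,\ell_{i-1}$, let $\ell_i$ be a rich line on which $f_i$ does not vanish. Otherwise stop. Call the resulting family $\mathcal L$.

For $Q\subset\mathcal L$, let $H_Q(d)$ be the dimension of the space of polynomials in $(t,x)$ of degree at most $d$, modulo those vanishing on all lines of $Q$. The polynomials $t^jf_i$, with $0\le j<D$ and $\ell_i\in Q$, are independent in this quotient for $d=2D$. To see this, restrict a relation to the line with the least index occurring in it. Hence
$$H_Q(2D)\ge D|Q|. \tag{4.1}$$
In particular, $|\mathcal L|\lesssim D^N$. The stopping rule gives $(D+1)|\mathcal L|\ge\binom{D+n}{n}$. Thus
$$|\mathcal L|\asymp D^N. \tag{4.2}$$

### Step 2. Cores and the last scale

Let $K_c(Q,e)$ be the union of all $Q'\subset Q$ such that $\rho(\ell;Q',e)\le c$ for every $\ell\in Q'$. Since $\rho$ is nonincreasing in the family, $K_c(Q,e)$ itself has this property. It is nondecreasing in $c$ and $Q$, and nonincreasing in $e$.

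Put $e_*=\lceil2D/\kappa\rceil$. Let $E_*$ be the power of two in $[C_0e_*,2C_0e_*)$, where $C_0=C_0(n)$ is large. Then $\kappa E_*\le6C_0D$. By taking $\eta<1/(6C_0)$, we ensure
$$\kappa E_*<p. \tag{4.3}$$

We claim that $Q=K_{2N-2}(\mathcal L,E_*)$ is empty. By (4.1), $h_Q(e_*)\ge D|Q|$. Lemma 4 and (3.1) give
$$(E_*/e_*)^3D|Q|\lesssim h_Q(E_*)\lesssim(E_*/e_*)D|Q|,$$
with constants independent of $C_0$. For $C_0$ large, this forces $Q=\emptyset$.

### Step 3. Decomposing the scales

To each $\ell\in\mathcal L$ we assign a *profile* $(E_1,\dots,E_N)$. Start with $Q_{N+1}=\mathcal L$. For $w=N,N-1,\dots,1$, let $E_w$ be the least element of $\{1,2,4,\dots\}$ such that
$$\ell\notin K_{2w-2}(Q_{w+1},E_w),$$
and set
$$Q_w=\begin{cases}K_{2w-2}(Q_{w+1},E_w/2),&E_w\ge2,\\ Q_{w+1},&E_w=1.\end{cases}$$

By Step 2, $E_N$ exists and $E_N\le E_*$. For $w<N$, we have
$$K_{2w-2}(Q_{w+1},E_{w+1})\subset K_{2w}(Q_{w+2},E_{w+1}),$$
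and the right side does not contain $\ell$. So $E_w$ exists and $E_w\le E_{w+1}$. Each $E_w$ takes one of at most $\Lambda=1+\log_2E_*\lesssim\log(D/\kappa)$ values.

The sets $Q_w$ contain $\ell$ and depend only on its profile. Call the set $X$ of all lines with a given profile a *class*. It satisfies
$$X\subset Q_1\subset\dots\subset Q_{N+1},\qquad X\cap K_{2w-2}(Q_{w+1},E_w)=\emptyset\quad(1\le w\le N). \tag{4.4}$$

Put $Q_0=X$ and $E_0=1$. For $1\le w\le N$,
$$h_{Q_w}(E_w)\gtrsim(E_w/E_{w-1})^{2N+3-2w}\,h_{Q_{w-1}}(E_{w-1}).$$
If $E_w=E_{w-1}$, this is monotonicity. Otherwise it follows from Lemma 4 applied to $Q_w$, with $e=E_{w-1}$, $E=E_w/2$ and $c=2w-2$.

Multiplying these inequalities and using (3.1), we obtain
$$E_N\,(E_1\cdots E_N)^2\,h_X(1)\lesssim h_{Q_N}(E_N)\lesssim\kappa E_N|\mathcal L|. \tag{4.5}$$

### Step 4. Discarding degenerate classes

Call a class $X$ *degenerate* if a nonzero polynomial in $(t,x)$ of degree at most $\kappa$ vanishes on all its lines. All multiples of that polynomial then vanish on these lines too. By (4.1),
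$$D|X|\le\binom{2D+n}{n}-\binom{2D-\kappa+n}{n}\lesssim\kappa D^N.$$
There are at most $\Lambda^N$ classes. By (4.2), the degenerate ones contain a fraction $O(\Lambda^N\kappa/D)$ of $\mathcal L$. Since $D/\kappa\ge1/(2\eta)$, this fraction is at most $1/2$ for small $\eta$. Fix such an $\eta$, also requiring $10N^3\eta^2\le1$.

A nondegenerate class has $h_X(1)\ge\binom{\kappa+n}{n}\gtrsim\kappa^{N+1}$. By (4.2) and (4.5), its profile satisfies
$$E_1\cdots E_N\lesssim(D/\kappa)^{N/2}. \tag{4.6}$$

### Step 5. Counting incidences

Fix a nondegenerate class $X$ and an index $w$. By (4.4), every nonempty $X'\subset X$ contains a line with $\rho(\ell;X',E_w)\ge2w-1$. We can therefore order $X$ so that
$$\rho(\ell;X^{w}_{\ge\ell},E_w)\ge2w-1\qquad\text{for every }\ell\in X,$$
where $X^{w}_{\ge\ell}$ consists of $\ell$ and the lines after it. The order may depend on $w$.

By (4.3), Lemma 5 applies to each pair $(\ell,X^w_{\ge\ell})$. Call an incidence $(z,\ell)$, with $z\in P\cap\ell$, *good* if $z$ is not an exception in Lemma 5 for any $w$. Each line has at most $5N^3\kappa\le k/2$ exceptional points. So the nondegenerate classes have at least $k|\mathcal L|/4$ good incidences in total.

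Fix $z\in P$, and let $\Theta$ be the set of slopes of lines $\ell\in X$ for which $(z,\ell)$ is good. Distinct lines through $z$ have distinct slopes. We claim that $\Theta$ is $(w,6N^2E_w)$-peelable for every $w$.

Given a nonempty $\Theta'\subset\Theta$, let $\ell$ be the first of the corresponding lines in the order for $w$. Then $\Theta'\subset\Theta_z(X^w_{\ge\ell})$. Since $(z,\ell)$ is good, $r(a_\ell;\Theta',6N^2E_w)\ge w$, as claimed.

Lemma 6 now gives $|\Theta|\lesssim E_1\cdots E_N$. Sum this over the nondegenerate classes. For fixed $E_2,\dots,E_N$, the sum over $E_1$ is geometric, and its largest term obeys (4.6). Thus each point is in $\lesssim\Lambda^{N-1}(D/\kappa)^{N/2}$ good incidences. Consequently,
$$kD^N\lesssim|P|\,\Lambda^{N-1}(D/\kappa)^{N/2}.$$
Since $D\asymp u$, $\kappa\asymp k$ and $\Lambda\lesssim\log(2u/k)$, this is Theorem 2. ∎

## 5. Proof of Corollary 3

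The cases $p=2$ and $\mathcal L=\emptyset$ are trivial, so exclude them. Let $\nu=(p^n-1)/(p-1)$ be the number of directions, and put
$$s=\lceil\nu/|\mathcal L|\rceil\lesssim p^{n-1}/|\mathcal L|.$$
Choose $g_1,\dots,g_s\in GL_n(\mathbb F_p)$ independently and uniformly. Each direction occurs in $\bigcup_ig_i\mathcal L$ with probability
$$1-(1-|\mathcal L|/\nu)^s>1/2 .$$
Fix a choice for which at least half of the directions occur, and let $P'=\bigcup_ig_iP$.

Suppose a nonzero polynomial of degree $d$ vanishes on all $k$-rich lines of $P'$. Then $d\ge1$, and its top homogeneous part vanishes on at least half of the directions. That part therefore has more than $p^n/2$ zeros in $\mathbb F_p^n$. The Schwartz–Zippel lemma gives $d>p/2$.

Apply Theorem 2 to $P'$, with $u=\lceil p/2\rceil$ and with $\min\{k,u\}\ge k/2$ in place of $k$. This gives
$$s|P|\ge|P'|\gtrsim\frac{k^{(n+1)/2}\,p^{(n-1)/2}}{\log^{n-2}(2p/k)}.$$
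Dividing by $s$ proves the corollary. ∎

## References

[BC] B. Bukh, T.-W. Chao, *Sharp density bounds on the finite field Kakeya problem*, Discrete Analysis (2021).

[Ch] M. Chardin, *Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique*, Bull. Soc. Math. France 117 (1989).

[CP] M. Chardin, P. Philippon, *Régularité et interpolation*, J. Algebraic Geom. 8 (1999).

[CY] T.-W. Chao, H.-H. H. Yu, *Finite field Nikodym problem for spread line sets*, preprint (2026).

[DKSS] Z. Dvir, S. Kopparty, S. Saraf, M. Sudan, *Extensions to the method of multiplicities, with applications to Kakeya sets and mergers*, SIAM J. Comput. 42 (2013).

[FLS] C. Feng, L. Li, J. Shen, *Some inequalities in functional analysis, combinatorics, and probability theory*, Electron. J. Combin. 17 (2010).

[Ga] S. Gan, *Furstenberg set problem and exceptional set estimate in prime fields: dimension two implies higher dimensions*, arXiv:2409.11637.

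[GK] V. Guruswami, S. Kopparty, *Explicit subspace designs*, Combinatorica 36 (2016).

[GKS] A. Guo, S. Kopparty, M. Sudan, *New affine-invariant codes from lifting*, ITCS 2013.

[HPVZ] Z. Hunter, C. Pohoata, J. Verstraete, S. Zhang, *Large point-line matchings and small Nikodym sets*, arXiv:2601.19879.

[Le] M. Lewko, *A Szemerédi–Trotter theorem in arbitrary fields*, arXiv:2609.27023.

[LSW] B. Lund, S. Saraf, C. Wolf, *Finite field Kakeya and Nikodym sets in three dimensions*, SIAM J. Discrete Math. 32 (2018).

[MX] C. Miao, R. Xie, *The Szemerédi–Trotter estimate in finite field with its applications*, arXiv:2609.35190.

[OS] T. Orponen, P. Shmerkin, *Projections, Furstenberg sets, and the ABC sum-product problem*, arXiv:2301.10199.

[PSTX] T. Pham, C.-Y. Shen, D. T. Tran, B. Xue, *Quadratic distances in even dimensions over prime fields*, arXiv:2610.01795.

[RW] K. Ren, H. Wang, *Furstenberg sets estimate in the plane*, arXiv:2308.08819.

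[Sh] Jiahe Shen, *$p$-adic sum-product, projections, and Furstenberg sets*, arXiv:2607.12251.

[Ta] T. Tao, *New Nikodym set constructions over finite fields*, preprint (2025).

[TYZ] J. Tidor, H.-H. H. Yu, D. Zakharov, *The Erdős distinct distances problem in $\mathbb R^3$*, arXiv:2608.14454.

[Wa] M. Walsh, *The polynomial method over varieties*, Invent. Math. 222 (2020).

[Wo] T. Wolff, *Recent work connected with the Kakeya problem*, in Prospects in Mathematics, AMS (1999).

[WW] H. Wang, S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.

[Z1] R. Zhang, *On configurations where the Loomis–Whitney inequality is nearly sharp and applications to the Furstenberg set problem*, Mathematika 61 (2015).

[Z2] R. Zhang, *Polynomials with dense zero sets and discrete models of the Kakeya conjecture and the Furstenberg set problem*, arXiv:1403.1352.
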